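\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,linkcolor=red,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathbb H}
\newcommand{\dimH}{\dim_{\mathcal H}}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\TT}{\mathbb T}

\title[Projections of invariant measures]{Projections of invariant measures and quantum limits on hyperbolic three-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study how the dimension of a measure invariant under the geodesic flow changes when the measure is projected to the base manifold. Ledrappier and Lindenstrauss settled this question for surfaces, and their theorem is known to fail in higher dimensions. We solve the problem for closed hyperbolic three-manifolds: an ergodic measure of entropy $h$ projects to a measure of dimension $\min\{3,1+2h\}$, unless it is carried by a totally geodesic surface. The proof straightens the geodesics and applies the Kakeya estimate of Wang and Zahl, whose non-clustering hypothesis we deduce from a rigidity theorem for the frame flow.

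As a consequence, a quantum limit on such a manifold either charges a closed totally geodesic surface or cannot be carried by a set of Hausdorff dimension less than three.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Invariant measures, projections and unions of lines}
We first fix the notion of dimension used in this paper.

\begin{definition}
A finite Borel measure $\sigma$ on a manifold has \textbf{dimension} $\alpha$, written $\dim\sigma=\alpha$, if
\[
\lim_{r\to0}\frac{\log\sigma(B(x,r))}{\log r}=\alpha\quad\text{for $\sigma$-almost every }x.
\]
\end{definition}

Let $M$ be a closed Riemannian manifold, let $\pi:T^1M\to M$ be the canonical projection, and let $\mu$ be a probability measure on $T^1M$ invariant under the geodesic flow. Marstrand's theorem says that almost every projection of a measure has the largest possible dimension, but it gives no information about the single map $\pi$.

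In 2003, Ledrappier and Lindenstrauss \cite{LL} proved that on a surface $\pi$ does behave like a typical projection. It preserves the Hausdorff dimension of $\mu$ if this dimension is at most $2$, and $\pi_*\mu$ is absolutely continuous otherwise. Hovila, J\"arvenp\"a\"a, J\"arvenp\"a\"a and Ledrappier \cite{HJJL} later found singular projections at the critical dimension $2$. In 2005, J\"arvenp\"a\"a, J\"arvenp\"a\"a and Leikas \cite{JJL} showed that dimension need not be preserved when $\dim M\ge3$, and explained why the transversality method breaks down there. This leaves the following question.

\begin{problem}\label{problem}
Let $\dim M\geq3$. For which ergodic invariant measures $\mu$ is $\dim\pi_*\mu=\min\{\dim M,\dim\mu\}$?
\end{problem}

From now on $M=\Gamma\backslash\HH^3$ is a closed oriented manifold of curvature $-1$, and $\mu$ is an ergodic invariant probability measure of entropy $h\in[0,2]$. Then $\dim\mu=1+2h$. There is one visible way to lose dimension.

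\begin{definition}
We say that $\mu$ is \textbf{carried by a totally geodesic surface} if there is a plane $\Pi\subset\HH^3$ such that $\mu$-almost every geodesic has a lift contained in $\Pi$. The image of $\Pi$ in $M$ need not be closed.
\end{definition}

For example, the Liouville measure of a closed totally geodesic surface in $M$ has dimension $3$, while its projection has dimension $2$. We show that there is no other obstruction, which answers Problem \ref{problem} for closed hyperbolic three-manifolds.

\begin{theorem}\label{main}
Let $\mu$ be an ergodic measure of entropy $h$ for the geodesic flow on a closed oriented hyperbolic three-manifold. Then
\[
\dim\pi_*\mu=
\begin{cases}
\min\{2,\,1+2h\}&\text{if $\mu$ is carried by a totally geodesic surface},\\
\min\{3,\,1+2h\}&\text{otherwise}.
\end{cases}
\]
\end{theorem}

No regularity of $\mu$ is assumed. To our knowledge, the formula is new even for equilibrium states.

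Our starting point is an idea of Gao, Liu and Xi \cite{GLX}. They used Beltrami's maps to turn the geodesics of a space form into straight lines, and so transferred the Kakeya theorem of Wang and Zahl \cite{WZ} to Nikodym sets on manifolds. The same change of variables turns $\pi_*\mu$ into a measure on the union of a $2h$-dimensional family of lines in $\R^3$. The dimension of the family alone does not suffice. The sharp lower bound for such a union is $2$ when $\frac12\le h\le1$, and $2h$ when $1\le h\le\frac32$; see \cite{Zahl}. Moreover, our lines need not point in many directions, so the Kakeya set theorem does not apply directly.

What does apply is the estimate of \cite{WZ} for tubes that do not cluster in convex sets. Verifying its hypothesis is the main work of this paper. We show that clustering forces the frame flow to have more than half of its entropy along totally geodesic planes (Section \ref{sec:frame}). We then prove that this happens only if $\mu$ is carried by a single surface (Theorem \ref{rigid}).

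Several ingredients of these two steps have a history. The counting argument in Section \ref{sec:frame} is a form of dimension conservation, in the tradition of \cite{LY,Fur,HS}. Transverse entropy was studied by Ledrappier and Xie \cite{LX}. The combination of incidence estimates for circles with a closing lemma follows the work of Lindenstrauss and Mohammadi \cite{LM} on effective density; see also \cite{EMV} for closing lemmas of this type. The incidence theorem that we use is due to F\"assler, Liu and Orponen \cite{FLO}.

\subsection{Equilibrium states and quantum limits}
The first consequence of Theorem \ref{main} concerns the most familiar invariant measures.

\begin{corollary}\label{gibbs}
If $\mu$ is the equilibrium state of a H\"older potential on $T^1M$, then $\dim\pi_*\mu=\min\{3,\dim\mu\}$.
\end{corollary}

The second concerns eigenfunctions of the Laplacian.

\begin{definition}
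A \textbf{quantum limit} on $M$ is a weak limit of measures $|\varphi_j|^2\,d\mathrm{vol}$, where the $\varphi_j$ are $L^2$-normalized eigenfunctions whose eigenvalues tend to infinity.
\end{definition}

Anantharaman and Nonnenmacher \cite{AN} proved that a quantum limit on $M$ is the projection of an invariant measure of entropy at least $1$. This is exactly the entropy of the Liouville measure of a totally geodesic surface, and it is also the threshold for full dimension in Theorem \ref{main}.

\begin{corollary}\label{quantum}
Let $\varpi$ be a quantum limit on $M$ which gives zero mass to every closed totally geodesic surface. Then every Borel set $A\subset M$ with $\varpi(A)=1$ has Hausdorff dimension $3$.
\end{corollary}

Many closed hyperbolic three-manifolds contain no closed totally geodesic surface \cite{MR}, and on them the conclusion holds for every quantum limit. Kim and Miller \cite{KM} studied the closed supports of semiclassical measures on hyperbolic manifolds. Corollary \ref{quantum} is of a different nature, since a measure of full support can be carried by a set of small dimension.

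\subsection{Organization}
In Section \ref{sec:straight}, we straighten the geodesics and reduce Theorem \ref{main} to a non-concentration property of their endpoints. In Section \ref{sec:frame}, we bound the number of endpoints near a circle in terms of leafwise measures of the frame flow. Section \ref{sec:rigid} contains the rigidity theorem, the proof of Theorem \ref{main}, and the proofs of the corollaries.

We write $\cN_r(Z)$ for the least number of balls of radius $r$ that cover $Z$, and $Z^r$ for the $r$-neighborhood of $Z$.

\section{The projection problem and the Kakeya estimate}\label{sec:straight}

\subsection{Straightening the geodesics}
Fix an arbitrary point $o\in\HH^3$, and use the hyperboloid model in $\R^{3,1}$ with $o=(1,0,0,0)$. As in \cite{GLX}, the map
\[
(x_0,x_1,x_2,x_3)\longmapsto(x_1,x_2,x_3)/x_0
\]
is a diffeomorphism onto the unit ball of $\R^3$. It sends geodesics to chords and totally geodesic planes to flat discs. It is bi-Lipschitz on compact sets, so it preserves dimension. We identify $\partial\HH^3$ with the unit sphere.

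An oriented geodesic $\ell$ is determined by its endpoints $(\ell^-,\ell^+)$, and we measure the distance between geodesics by the distance between these pairs. The lift of $\mu$ to $T^1\HH^3$ has the form $\nu\times dt$, where $\nu$ is a $\Gamma$-invariant Radon measure on the space of oriented geodesics. For a set $\cL$ of geodesics, put $\cL^\pm=\{\ell^\pm:\ell\in\cL\}$.

Fix $R_0>1+\operatorname{diam}M$. A circle in $\partial\HH^3$ is \emph{admissible} if it bounds a plane that meets $\overline B(o,R_0)$. The radii of admissible circles are bounded below. Let $\mathcal G$ be the set of geodesics meeting the open hyperbolic ball $B(o,1)$.

We say that an estimate holds \emph{on large sets} if almost all of the measure space in question is covered by countably many compact sets, on each of which the estimate holds with a constant depending on the set. Finitely many such estimates hold simultaneously on large sets. Every set of positive measure contains a compact set of positive measure on which they hold.

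\begin{lemma}\label{entropy}
Let $\epsilon>0$. On large sets $\cL$ in $(\mathcal G,\nu)$, for all sufficiently small $r$,
\begin{gather}
C^{-1}r^{2h+\epsilon}\le\nu(B(\ell,r))\le Cr^{2h-\epsilon}\qquad(\ell\in\cL),\label{ball}\\
\cN_r(\cL^\pm)\le Cr^{-h-\epsilon}.\label{ends}
\end{gather}
\end{lemma}

\begin{proof}
This is the Brin--Katok theorem \cite{BK}, in its two-sided and one-sided forms, together with Egorov's theorem. Indeed, in curvature $-1$ a Bowen ball for the time interval $[-T,T]$ is comparable to the product of $B(\ell,e^{-T})$ with a fixed interval in the flow direction. This gives \eqref{ball}. On large sets, a Bowen ball for the interval $[0,T]$ has measure at least $C^{-1}e^{-(h+\epsilon)T}$. Geodesics whose forward endpoints are $Ce^{-T}$-separated give disjoint Bowen balls inside a fixed compact set. This gives \eqref{ends} for $\cL^+$, and reversing time gives it for $\cL^-$.
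\end{proof}

In particular $\dim\mu=1+2h$. Since $\pi$ is Lipschitz, the upper local dimension of $\pi_*\mu$ is at most $\min\{3,1+2h\}$ almost everywhere. For the matching lower bound, it suffices to bound from below the Hausdorff dimension of every Borel set of positive $\pi_*\mu$-measure.

The first case of Theorem \ref{main} is planar. It is essentially the theorem of \cite{LL}, and we include the short argument.

\begin{prop}\label{surface}
If $\mu$ is carried by a totally geodesic surface, then $\dim\pi_*\mu=\min\{2,1+2h\}$.
\end{prop}

\begin{proof}
The upper bound holds because the lift of $\pi_*\mu$ is carried by countably many planes. Let $A$ have positive measure. After lifting, there is a plane and a compact set $\cL$ of chords in it such that $\nu(\cL)>0$, \eqref{ball} holds on $\cL$, and each chord meets $A$ in positive length. We may assume that the chords lie on graphs $y=u+xw$, with $(u,w)$ a bi-Lipschitz parameter.

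By Marstrand's theorem \cite{Mattila}, for almost every $x$ the image of $\nu|_{\cL}$ under $(u,w)\mapsto u+xw$ vanishes on sets of dimension less than $\min\{1,2h-\epsilon\}$. By Fubini's theorem, this image charges the slice of $A$ over $x$ for a set of $x$ of positive length. The slicing inequality for Hausdorff measures gives $\dimH A\ge1+\min\{1,2h-\epsilon\}$.
\end{proof}

\subsection{Reduction to the Kakeya estimate}
A $\delta$-tube is the $\delta$-neighborhood of a unit segment. For a finite family $\TT$ of $\delta$-tubes, let $\Delta(\TT)$ be the least constant such that every convex set $W$ contains at most $\Delta(\TT)|W|/|T|$ tubes of $\TT$, where $|T|$ is the volume of one tube.

\begin{theorem}[{\cite[Corollary 1.10]{WZ}}]\label{kakeya}
For every $\epsilon>0$ there is $K$ such that the following holds for all small $\delta$. Let $\TT$ be a family of essentially distinct $\delta$-tubes in the unit ball of $\R^3$, and let $Y(T)\subset T$ satisfy $|Y(T)|\ge\lambda|T|$. Then
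\[
\Bigl|\bigcup_{T\in\TT}Y(T)\Bigr|\ge\delta^\epsilon\lambda^K\Delta(\TT)^{-1}(\#\TT)|T|.
\]
\end{theorem}

Chords that cluster in a thin box have their endpoints near an arc of a circle. This suggests the following condition.

\begin{definition}\label{avoid}
The measure $\mu$ \textbf{avoids circles} if, for every choice of $o$ and every $\epsilon>0$, the estimate
\begin{equation}\label{NC}
\cN_r(\cL^\pm\cap S^r\cap D)\le Cr^{-\epsilon}(R/r)^{h/2}
\end{equation}
holds on large sets $\cL$ in $(\mathcal G,\nu)$, uniformly over all $0<r\le R\le1$, all admissible circles $S$, and all spherical discs $D$ of radius $R$.
\end{definition}

\begin{prop}\label{reduction}
If $\mu$ avoids circles, then $\dim\pi_*\mu=\min\{3,1+2h\}$.
\end{prop}

\begin{proof}
Let $A$ be a Borel set with $\pi_*\mu(A)>0$, and let $\alpha>\dimH A$. We must show that $\alpha\ge\min\{3,1+2h\}$. After shrinking $A$, lifting it and choosing $o$ suitably, we may assume that $A$ lies in the Euclidean ball $B(0,\frac1{10})$. Fix $\epsilon>0$. There are $c>0$ and a compact set $\cL\subset\mathcal G$ of positive measure on which \eqref{ball} and \eqref{NC} hold, and whose chords all meet $A$ in length at least $c$.

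Let $k_0$ be large. Cover $A$ by dyadic cubes of side at most $2^{-k_0}$ such that the sum of the $\alpha$-th powers of the sides is at most $1$. Let $A_k$ be the union of the cubes of side $2^{-k}$. By pigeonholing twice, there are $k\ge k_0$ and $\cL_k\subset\cL$ such that $\nu(\cL_k)\ge k^{-2}\nu(\cL)$ and each chord in $\cL_k$ meets $A_k$ in length at least $ck^{-2}$.

Put $\delta=2^{-k}$, and choose a maximal $C_1\delta$-separated subset of $\cL_k$, where $C_1$ is a large constant. For each chosen chord, take the $\delta$-tube around the unit segment centered at its point nearest to the origin. This gives a family $\TT$ of essentially distinct tubes, and \eqref{ball} shows that
\begin{equation}\label{many}
\#\TT\gtrsim\delta^{-2h+2\epsilon}.
\end{equation}
The sets $Y(T)=T\cap A_k^\delta$ have density $\gtrsim k^{-2}$, and their union has volume $\lesssim\delta^{3-\alpha}$.

We now estimate $\Delta(\TT)$. By John's theorem, it suffices to count the tubes in a box $W$ with sides comparable to $r$, $R$ and $1$, where $\delta\le r\le R\le1$. If $r$ is bounded below, the bound \eqref{box} below follows from \eqref{ball} alone. Otherwise, the plane of the two longer axes of $W$ passes near the origin, so it meets the sphere in an admissible circle $S$. The chords of the tubes in $W$ cross the sphere transversally. Hence their endpoints lie in $S^{Cr}$, and in two discs of radius $CR$.

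By \eqref{NC}, these chords lie in $\lesssim\delta^{-2\epsilon}(R/r)^h$ balls of radius $r$ in the space of geodesics. By \eqref{ball}, each such ball contains $\lesssim\delta^{-2\epsilon}(r/\delta)^{2h}$ of the chosen chords. Therefore
\begin{equation}\label{box}
\#\{T\in\TT:T\subset W\}\lesssim\delta^{-4\epsilon}(rR/\delta^2)^h.
\end{equation}
Since $1\le rR/\delta^2\le\delta^{-2}$, this gives $\Delta(\TT)\lesssim\delta^{-4\epsilon}\max\{1,\delta^{2-2h}\}$. Theorem \ref{kakeya} and \eqref{many} now yield
\[
\delta^{3-\alpha}\gtrsim\delta^{8\epsilon}\min\{\delta^{2-2h},1\}.
\]
The implicit constant does not depend on $k_0$. Letting $k_0\to\infty$ and then $\epsilon\to0$ completes the proof.
\end{proof}

\section{The frame flow and endpoints near a circle}\label{sec:frame}

\subsection{Entropy along a plane}
Let $G=\mathrm{PSL}_2(\mathbb C)$, with a left-invariant metric, and let $H=\mathrm{PSL}_2(\R)$. We identify $\partial\HH^3$ with the Riemann sphere in such a way that $o$ is fixed by $\mathrm{PSU}(2)$. The frame bundle of $M$ is $X=\Gamma\backslash G$. Put
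\[
a_t=\begin{pmatrix}e^{t/2}&0\\0&e^{-t/2}\end{pmatrix},\qquad
k_\theta=\begin{pmatrix}e^{i\theta/2}&0\\0&e^{-i\theta/2}\end{pmatrix},\qquad
n(z)=\begin{pmatrix}1&0\\z&1\end{pmatrix}.
\]
The frame flow is $x\mapsto xa_t$, and $n(z)a_t=a_tn(e^tz)$.

A frame $g\in G$ determines a geodesic with endpoints $g^-=g(0)$ and $g^+=g(\infty)$. It also determines a circle $S(g)=g(\R\cup\{\infty\})$ through these points, and $S(g)$ depends only on $gH$. Let $\Omega$ be the compact set of frames based in $\overline B(o,R_0)$. Then $\Gamma\Omega=G$, and $S(g)$ is admissible for $g\in\Omega$. For $E\subset G$, we write $E^\pm=\{g^\pm:g\in E\}$ and $S(E)=\{S(g):g\in E\}$.

An \emph{ergodic lift} of $\mu$ is an ergodic $a_t$-invariant probability measure $\hat\mu$ on $X$ that projects to $\mu$. Ergodic lifts exist, and if $\hat\mu$ is one, then so is its translate by $k_\theta$. We also write $\hat\mu$ for the corresponding $\Gamma$-invariant measure on $G$. Large sets of frames are taken in $(\Omega,\hat\mu)$.

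Let $\hat\mu_x^U$ be the leafwise measures of $\hat\mu$ along $U=\{n(s):s\in\R\}$, viewed as Radon measures on $\R$. We use the following standard facts, which can be found in \cite[Sections 6 and 7]{EL}.
\begin{enumerate}
\item[(L1)] If $x$ and $xn(s)$ belong to a certain conull set, then $\hat\mu^U_{xn(s)}$ is proportional to the translate of $\hat\mu_x^U$ by $-s$.
\item[(L2)] The limit
\[
f^+=\lim_{r\to0}\frac{\log\hat\mu_x^U([-r,r])}{\log r}
\]
exists almost everywhere. It is flow invariant, hence constant. We have $0\le f^+\le1$, and $f^+=1$ only if $\hat\mu$ is $U$-invariant.
\item[(L3)] Null sets are $\hat\mu_x^U$-null for almost every $x$. If $E\subset X$ is Borel, then $\{s\in[-1,1]:xn(s)\in E\}$ has positive $\hat\mu_x^U$-measure for almost every $x\in E$.
\end{enumerate}
The number $f^+$ is the entropy contribution of $U$. By the mass distribution principle, these facts give
\begin{equation}\label{fiber}
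\dimH\{s\in[-1,1]:xn(s)\in E\}\ge f^+\quad\text{for almost every }x\in E.
\end{equation}
Since $(gn(s))^+=g(1/s)$, comparing \eqref{fiber} with \eqref{ends} shows that $f^+\le h$.

We define $f^-$ in the same way, using the transpose of $U$. Right multiplication by $\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)\in H$ reverses time, interchanges $g^+$ with $g^-$, and preserves $S(g)$. So every statement about $f^+$ has a counterpart for $f^-$.

\subsection{Counting endpoints}
Consider the chart $\zeta_g(\xi)=1/(g^{-1}\xi)$. It sends $g^+$ to $0$, sends $(gn(z))^+$ to $z$, and sends $S(g)$ to the real axis. For $g\in\Omega$, these charts are uniformly bi-Lipschitz near $g^+$.

If an admissible circle $S$ passes close to $g^+$, then $\zeta_g(S)$ has uniformly bounded curvature. Let $\angle(g,S)\in\R/\pi\mathbb Z$ be its direction at the point nearest to $0$. Since $\zeta_{gk_\theta}=e^{i\theta}\zeta_g$, we have
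\begin{equation}\label{rotate}
\angle(gk_\theta,S)=\angle(g,S)+\theta.
\end{equation}

\begin{lemma}\label{count}
Let $\hat\mu$ be an ergodic lift and let $\epsilon>0$. There is $\rho>0$ such that the following holds on large sets $E\subset\Omega$. For all small $r$, all $R\in[r,1]$, all admissible circles $S$ and all discs $D$ of radius $R$,
\[
\cN_r\bigl(\{g^+:g\in E,\ g^+\in S^r\cap D,\ |\angle(g,S)|\le\rho\}\bigr)\le Cr^{-\epsilon}(R/r)^{f^+}.
\]
\end{lemma}

\begin{proof}
Write $f=f^+$ and $\eta=\epsilon/4$. In this proof, $c_0$, $C_0$ and the constants in $O(\cdot)$ depend only on $\Omega$. We first treat one block of scales, and then iterate along orbits.

The map $a_\tau$ is ergodic for all but countably many $\tau$. By (L2), we can choose such a $\tau$, so large that $2C_0\le e^{\eta\tau}$, together with a compact subset $K$ of the conull set in (L1), such that $\hat\mu(K)>1-\eta$ and
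\[
\hat\mu_x^U([-e^{-\tau},e^{-\tau}])\ge e^{-(f+\eta)\tau}\hat\mu_x^U([-3,3])>0\qquad(x\in K).
\]
For $x\in K$, let $Z(x)=\{s\in[-1,1]:xn(s)\in K\}$. By (L1), the interval of radius $e^{-\tau}$ about any point of $Z(x)$ carries at least the proportion $e^{-(f+\eta)\tau}$ of $\hat\mu_x^U([-2,2])$. So $Z(x)$ is covered by at most $e^{(f+\eta)\tau}$ open intervals of radius $3e^{-\tau}$.

There is $\rho_1\in(0,e^{-\tau})$ such that, for every $x\in K$, the same covering bound holds for
\[
Z'(x)=\{s\in[-1,1]:\operatorname{dist}(xn(s),K)\le\rho_1\}.
\]
If not, there would be counterexamples $x_j\to x\in K$ with $\rho_1\to0$. Each would have a point $s_j$ outside the open cover of $Z(x)$ with $\operatorname{dist}(x_jn(s_j),K)\to0$. A limit point of the $s_j$ would lie in $Z(x)$ but outside its cover, which is absurd. Let $\rho$ be a sufficiently small multiple of $\rho_1$.

Call $j\ge0$ \emph{bad} for $g$ if $\Gamma ga_{j\tau}\notin K$, and \emph{good} otherwise. By Birkhoff's theorem, on large sets $E$ there are at most $\eta J+C$ bad indices $j<J$, for every $J$. Splitting $E$ into finitely many pieces, we may assume that its diameter is at most $\rho$.

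Choose $J$ with $e^{-(J+1)\tau}<r\le e^{-J\tau}$. Divide the frames counted in the lemma into at most $2^J$ classes according to their set of bad indices $j<J$. Fix one class, and let $F$ be its set of forward endpoints.

We claim the following, for $j_0\le j\le J-j_0$, where $j_0\geq1$ depends only on $\rho$ and $\Omega$. The part of $F$ in a disc of radius $c_0e^{-j\tau}$ can be covered by discs of radius $c_0e^{-(j+1)\tau}$, whose number is at most
\[
C_0e^{\tau}\ \text{ if $j$ is bad},\qquad C_0e^{(f+\eta)\tau}\ \text{ if $j$ is good}.
\]
The first bound holds because $F\subset S^r$. For the second, put $t=j\tau$, and let $g,g'$ be frames of the class with forward endpoints in the disc. Write $g'=gn(z)p$, where $z=\zeta_g(g'^+)$ and $p$ is upper triangular. Then $p$ is within $O(\rho)$ of the identity, and $|z|\le e^{-t}$ if $c_0$ is small.

The circle $\zeta_g(S)$ passes within $O(r)$ of both $0$ and $z$. It has bounded curvature, and its direction near $0$ is within $\rho$ of the real axis. Hence
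\[
|\operatorname{Im}(e^tz)|=O(re^t+\rho+e^{-t})=O(\rho),
\]
by the choice of $j_0$. Now
\[
g'a_t=ga_t\,n(e^tz)\,(a_{-t}pa_t),
\]
and $a_{-t}pa_t$ stays within $O(\rho)$ of the identity for $t\ge0$. Both $\Gamma ga_t$ and $\Gamma g'a_t$ lie in $K$. It follows that
\[
\operatorname{Re}(e^tz)\in Z'(\Gamma ga_t),\qquad|\operatorname{Im}(e^tz)|\le e^{-\tau}.
\]
Keeping $g$ fixed and letting $g'$ vary proves the claim.

Apply the claim successively from scale $R$ down to scale $r$. The boundedly many indices outside $[j_0,J-j_0]$ cost a constant factor. Summing over the classes, we obtain at most
\[
C(2C_0)^J\,(R/r)^{f+\eta}\,e^{(\eta J+C)\tau}\lesssim r^{-3\eta}(R/r)^f
\]
discs of radius $r$.
\end{proof}

\begin{corollary}\label{criterion}
If $f^+\le h/2$ and $f^-\le h/2$ for every ergodic lift of $\mu$, then $\mu$ avoids circles.
\end{corollary}

\begin{proof}
Fix an ergodic lift $\hat\mu$, and apply Lemma \ref{count} to its translate by $k_\theta$. By \eqref{rotate}, on large sets for $\hat\mu$ we obtain the bound $Cr^{-\epsilon}(R/r)^{h/2}$ for the frames with $|\angle(g,S)+\theta|<\rho(\theta)$. Finitely many of these intervals of angles cover $\R/\pi\mathbb Z$, so the restriction on the angle can be dropped. The same argument applies to backward endpoints.

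Finally, the map $g\mapsto(g^-,g^+)$ sends a countable family of compact sets covering almost all of $\Omega$ to a countable family of compact sets covering almost all of $\mathcal G$. This gives \eqref{NC}.
\end{proof}

\section{Measures with large entropy along a plane}\label{sec:rigid}

\subsection{Proof of Theorem \ref{main}}
It remains to prove the following rigidity statement.

\begin{theorem}\label{rigid}
If some ergodic lift of $\mu$ satisfies $\max\{f^+,f^-\}>h/2$, then $\mu$ is carried by a totally geodesic surface.
\end{theorem}

The constant $1/2$ cannot be lowered, since Haar measure has $h=2$ and $f^\pm=1$. We prove the theorem in three steps. First, an incidence estimate shows that all of the entropy lies along $H$. Next, we deduce that the circles $S(g)$ form a very small family. Finally, a closing lemma shows that almost all of them belong to a countable family.

We need the following theorem on circular Furstenberg sets. A family of circles in the plane is measured through its centers and radii.

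\begin{theorem}[\cite{FLO}]\label{circular}
Let $0<t\le s\le1$ and $F\subset\R^2$. Suppose there is a family of circles of Hausdorff dimension at least $t$, each of which meets $F$ in a set of Hausdorff dimension at least $s$. Then $\dimH F\ge s+t$.
\end{theorem}

\begin{lemma}\label{dichotomy}
Let $\hat\mu$ be an ergodic lift, and put $t=2h-f^+-f^-\ge0$.
\begin{enumerate}
\item[(i)] If $E\subset\Omega$ is a Borel set of positive measure, then $\dimH S(E)\ge t$.
\item[(ii)] We have $h\ge f^\pm+\min\{t,f^\pm\}$.
\item[(iii)] If $\max\{f^+,f^-\}>h/2$, then $f^+=f^-=h$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Pass to a subset of positive measure on which Lemma \ref{count} holds in both time directions and the upper bound in \eqref{ball} holds. The latter is available for every compact family of geodesics, by $\Gamma$-invariance. Suppose that $S(g)$ lies within $r$ of a fixed admissible circle $S$. Then $g^\pm\in S^{Cr}$, and the angles at both endpoints are $O(r)$.

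For small $r$, Lemma \ref{count} therefore places the pairs $(g^-,g^+)$ in $O(r^{-f^+-f^--2\epsilon})$ balls of radius $r$. Each ball accounts for $\hat\mu$-measure $O(r^{2h-\epsilon})$. So the image of the restricted measure under $g\mapsto S(g)$ gives mass $O(r^{t-3\epsilon})$ to every ball of radius $r$. Now apply the mass distribution principle and let $\epsilon\to0$.

(ii) By symmetry, consider the sign $+$. Since $f^+\le h$, we may assume that $t>0$ and $f^+>0$. By \eqref{ends}, there is a compact set $E\subset\Omega$ of positive measure and small diameter with $\dimH E^+\le h+\epsilon$. The frames $gn(s)$, $s\in\R$, all determine the circle $S(g)$. Thus \eqref{fiber} gives
\[
\dimH(E^+\cap S(g))\ge f^+\quad\text{for almost every }g\in E.
\]
By (i), the circles with this property form a family of dimension at least $t$. Apply Theorem \ref{circular} after a stereographic projection from a point away from these circles. It gives $h+\epsilon\ge f^++\min\{t,f^+\}$.

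(iii) Suppose that $f^+>h/2$. Then (ii) gives $\min\{t,f^+\}\le h-f^+<f^+$, and so $t\le h-f^+$. By the definition of $t$, this means that $f^-\ge h$. Hence $f^-=h>0$. Now (ii) with the sign $-$ forces $t=0$, and therefore $f^+=h$.
\end{proof}

Let $v_0\in\R^{3,1}$ be a unit spacelike vector fixed by $H$, and put $v(g)=gv_0$. This is a unit normal of the plane bounded by $S(g)$. On $\Omega$, the distance between two such circles is comparable to the distance between their normals, taken up to sign.

\begin{lemma}\label{few}
Suppose that $f^+=h>0$, and let $0<\epsilon<h$. There is a set $K\subset X$ of positive measure such that
\[
\cN_r\bigl(\{v(g):g\in\Omega,\ \Gamma g\in K\}\bigr)\le Cr^{-6\epsilon}\qquad(0<r<1).
\]
\end{lemma}

\begin{proof}
Let $K_1\subset X$ be the image of a compact set of frames of positive measure whose endpoints satisfy \eqref{ends}. Put
\[
F=\{(gn(s))^+:g\in\Omega,\ |s|\le1,\ \Gamma gn(s)\in K_1\}.
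\]
Only finitely many $\Gamma$-translates of that compact set are involved, so $F$ is covered by $O(r^{-h-\epsilon})$ discs of radius $r$. Fix such a cover.

By \eqref{fiber}, there are $c>0$ and $K\subset K_1$ of positive measure such that, for $x\in K$, the compact set $\{s\in[-1,1]:xn(s)\in K_1\}$ has $(h-\epsilon)$-dimensional Hausdorff content at least $c$. Let $g\in\Omega$ with $\Gamma g\in K$. By Frostman's lemma, $F\cap S(g)$ carries a probability measure $\sigma_g$ with
\[
\sigma_g(B(\xi,r))\le Cr^{h-\epsilon},
\]
where $C$ does not depend on $g$.

For a small fixed $c'>0$, at least half of $\sigma_g^{\otimes3}$ is carried by triples of pairwise $c'$-separated points. So, for small $r$, the circle $S(g)$ meets $\gtrsim r^{-3(h-\epsilon)}$ triples of pairwise $c'/2$-separated discs of our cover. Each such triple determines a circle up to an error $O(r)$. There are $O(r^{-3(h+\epsilon)})$ triples in all. Hence a $Cr$-separated family of such circles has $O(r^{-6\epsilon})$ members.
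\end{proof}

\begin{proof}[Proof of Theorem \ref{rigid}]
By Lemma \ref{dichotomy}, we have $f^+=h>0$. We view $\Gamma$ as a subgroup of $\mathrm{SO}(3,1)$ and write $|\gamma|=d(o,\gamma o)$, so that $\|\gamma\|\lesssim e^{|\gamma|}$.

By local rigidity, $\Gamma$ can be conjugated to have entries in a number field \cite[Chapter 3]{MR}, and we work in such a basis. Since $\Gamma$ is cocompact, an element with $|\gamma|\le7T$ is a word of length $O(T)$ in fixed generators, for $T\geq1$. Its entries therefore have denominators and Galois conjugates of size $e^{O(T)}$. Taking field norms, we find a constant $L_0=L_0(\Gamma)$ with the following property:
\begin{equation}\label{liouville}
\parbox{0.84\textwidth}{if every row of a matrix is a row of some $\gamma-I$ with $\gamma\in\Gamma$ and $|\gamma|\le7T$, then each nonzero minor of the matrix has absolute value at least $e^{-L_0T}$.}
\end{equation}
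Put $L=L_0+30$ and $\epsilon=h/(20L)$, and let $K$ be given by Lemma \ref{few}.

By Birkhoff's theorem, there are $T_0$ and a set $K'\subset X$ of positive measure whose points visit $K$ during every time interval $[T,2T]$ with $T\ge T_0$. By \eqref{fiber}, for almost every $g$ with $\Gamma g\in K'$ the set
\[
Z=\{s\in[-1,1]:\Gamma gn(s)\in K'\}
\]
has Hausdorff dimension at least $h$. Fix such a $g$ and write $v=v(g)$. Below, $T$ is a large integer and constants may depend on $g$.

The set $Z$ contains $\gtrsim e^{(h-\epsilon)T}$ points that are $e^{-T}$-separated. For each of them, choose $t_s\in[T,2T]$ and $\gamma_s\in\Gamma$ such that the frame $\gamma_sgn(s)a_{t_s}$ lies in $\Omega$ and projects to $K$. Then $|\gamma_s|\le3T$. If $\gamma_s=\gamma_{s'}$, then the two geodesic rays are a bounded distance apart at time $T$, and so $|s-s'|\lesssim e^{-T}$. We thus obtain $\gtrsim e^{(h-\epsilon)T}$ distinct elements $\gamma_s$.

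Since $n(s)a_{t_s}\in H$, we have $v(\gamma_sgn(s)a_{t_s})=\gamma_sv$. By Lemma \ref{few}, all these vectors lie in $O(e^{6\epsilon LT})$ balls of radius $e^{-LT}$. Hence one ball contains $\gamma_sv$ for at least $e^{hT/2}$ distinct elements $\gamma_s$. Multiplying them on the left by the inverse of one of them, we obtain a set $\Sigma_T\subset\Gamma$ with
\begin{equation}\label{almost}
\#\Sigma_T\ge e^{hT/2},\qquad|\gamma|\le6T,\qquad|\gamma v-v|\lesssim e^{-(L-3)T}\quad(\gamma\in\Sigma_T).
\end{equation}
Let $W_T\subset\R^{3,1}$ be the space of vectors fixed by every element of $\Sigma_T$.

Consider the matrix whose rows are those of all $\gamma-I$ with $\gamma\in\Sigma_T\cup\Sigma_{T+1}$. Each row has norm at most $e^{8T}$, and its product with $v$ has size at most $e^{-(L-4)T}$. So every $4\times4$ minor is $O(e^{24T-(L-4)T})=O(e^{-(L_0+2)T})$. By \eqref{liouville}, all these minors vanish. That is,
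\[
W_T\cap W_{T+1}\ne\{0\}.
\]

On the other hand, $\dim W_T\le1$. Indeed, each nontrivial element of $\Gamma$ is loxodromic, and its fixed space in $\R^{3,1}$ is either zero or the orthogonal complement of the $2$-plane that spans its axis. If $\dim W_T\ge2$, then all nontrivial elements of $\Sigma_T$ share an axis and lie in one cyclic group. Such a group has $O(T)$ elements with $|\gamma|\le6T$, because the lengths of closed geodesics in $M$ are bounded below. This contradicts \eqref{almost}.

It follows that $W_T$ is a line $W$ which does not depend on $T$, for large $T$. Choose three independent rows from the matrices $\gamma-I$, $\gamma\in\Sigma_T$. Their common kernel is $W$, and by \eqref{liouville} they have a $3\times3$ minor of size at least $e^{-L_0T}$. Cramer's rule gives
\[
\operatorname{dist}(v,W)\lesssim e^{16T}e^{L_0T}e^{-(L-4)T}=e^{-10T}.
\]
Letting $T\to\infty$, we conclude that $v\in W$.

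Only countably many lines arise as the common fixed space of a finite subset of $\Gamma$. Thus $v(g)$ takes only countably many values on a set of frames of positive measure, and some value is taken with positive measure. Let $\Pi$ be the corresponding plane. The vectors in $T^1M$ whose geodesics lift into $\Pi$ form an invariant set of positive $\mu$-measure. By ergodicity, this set has full measure.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The first case is Proposition \ref{surface}. In the second case, Theorem \ref{rigid} shows that $f^\pm\le h/2$ for every ergodic lift. By Corollary \ref{criterion}, $\mu$ avoids circles, and Proposition \ref{reduction} applies.
\end{proof}

\subsection{Applications}

\begin{proof}[Proof of Corollary \ref{gibbs}]
An equilibrium state is ergodic, and its measure $\nu$ is equivalent to a product $\nu^-\times\nu^+$ of non-atomic measures of full support on $\partial\HH^3$; see \cite{PPS}. Suppose that $\mu$ is carried by a surface. Then almost every pair of endpoints lies on one of countably many circles. These circles have only countably many points of intersection, so $\nu^-$-almost every point lies on exactly one of them. By Fubini's theorem, $\nu^+$ is carried by a single circle. This contradicts full support, so the second case of Theorem \ref{main} applies.
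\end{proof}

\begin{lemma}\label{closed}
If an ergodic measure $\mu$ with $h\ge1$ is carried by a totally geodesic surface, then this surface is closed.
\end{lemma}

\begin{proof}
Let $\Pi$ be the plane. Since $h>0$, the measure $\nu$ has no atoms. Hence almost every geodesic lies in exactly one plane of the countable family $\Gamma\Pi$. Give equal weight to the two frames adapted to that plane, and let $\hat\mu$ be a typical ergodic component of the resulting measure on $X$. It is an ergodic lift, carried by at most two $H$-orbits.

The circles $S(g)$ now form a countable family, so Lemma \ref{dichotomy}(i) gives $f^++f^-\ge2h\ge2$. By (L2), $\hat\mu$ is invariant under $U$ and its transpose, and these generate $H$. Thus one of the two $H$-orbits carries a finite invariant measure. Such an orbit is closed \cite[Theorem 1.13]{Rag}, and therefore compact.
\end{proof}

\begin{proof}[Proof of Corollary \ref{quantum}]
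Passing to a subsequence of the eigenfunctions, write $\varpi=\pi_*\mu_0$, where $\mu_0$ is a semiclassical measure. It is invariant under the geodesic flow, and its entropy is at least $1$ by \cite{AN}. Entropy is the average of the entropies of the ergodic components. So the components with $h\ge1$ have positive total weight.

There are only countably many closed totally geodesic surfaces in $M$, and $\varpi$ charges none of them. By Lemma \ref{closed}, almost none of the components with $h\ge1$ is carried by a surface. By Theorem \ref{main}, almost all of them project to measures of dimension $3$. If $\varpi(A)=1$, then almost every projected component gives full mass to $A$. Hence $\dimH A=3$.
\end{proof}

\begin{remark}
Two questions are not answered here. First, we do not prove that $\pi_*\mu$ is absolutely continuous when $h>1$, which would be the analogue of the second part of the theorem of \cite{LL}. The loss $\delta^\epsilon$ in Theorem \ref{kakeya} rules this out by our method. Second, our proof uses Theorem \ref{kakeya} and is confined to dimension three. It is natural to ask whether, on closed hyperbolic manifolds of any dimension, totally geodesic submanifolds are the only obstruction in Problem \ref{problem}.
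\end{remark}

\end{document}
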